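# Generating permutations and invertible matrices by two operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lovász conjecture for a broad class of Cayley graphs of degree three and four. If a transitive permutation group is generated by two permutations, one of which moves at most $k$ points, then the corresponding Cayley graph has a Hamilton cycle, provided that the number of points is large in terms of $k$. The other generator is arbitrary. We also show that for all large $n$ and every $q$, the invertible $n\times n$ matrices over $\mathbb F_q$ have a cyclic Gray code that uses only a rotation of the rows, one fixed operation on three rows, and their inverses. This answers a question of Gregor, Hoang, Merino and Mička on Hamiltonicity for large $n$. Both results follow from one general criterion, which also applies to every reversible shift register with a local update rule.

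## 1. Introduction

A *Gray code* lists a family of objects so that each is obtained from its predecessor by one of a few permitted operations; see Mütze's survey [15]. When the objects form a group and the operations are generators, a cyclic Gray code is a Hamilton cycle in a Cayley graph.

Gregor, Hoang, Merino and Mička [10] constructed Gray codes for the general linear group $GL(n,q)$ from $\Theta(n)$ row operations. Their proof, like most in the area, uses induction over the subgroups generated by some of the operations. With only two generators those subgroups are cyclic, and the induction has nothing to start from. In this paper we develop a method for two generators.

### 1.1. Lovász conjecture

The following form of Lovász's question [12] goes back to Rapaport-Strasser [19].

**Conjecture 1.** *Every connected Cayley graph on at least three vertices has a Hamilton cycle.*

Removing generators only removes edges, so the conjecture concerns minimal generating sets. For the symmetric and general linear groups, these can have just two elements.

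### 1.2. Rotations and local operations

The classical two-generator instance is the *sigma-tau problem*, in which $S_n$ is generated by the rotation $\sigma=(1\,2\,\cdots\,n)$ and the swap $\tau=(1\,2)$. The third open question in [10] proposes an analogue for matrices. Let $\alpha$ generate $\mathbb F_q^*$, and consider these two operations:

- $\sigma$ shifts the rows cyclically;
- $\tau$ adds the first row to the last row and multiplies the second row by $\alpha$.

They generate $GL(n,q)$ for $n\ge3$ [24]. In both problems $\sigma$ has a long cycle, while $\tau$ acts locally.

### 1.3. Our results

**Theorem 1.** *For every $k$ there is $n_0$ with the following property. Let $\sigma$ and $\tau\neq1$ generate a transitive permutation group $G$ on at least $n_0$ points. If $\tau$ moves at most $k$ points, then $\mathrm{Cay}(G,\{\sigma,\tau\})$ has a Hamilton cycle.*

In particular, this covers all such generating pairs of $S_n$ and $A_n$, whatever the cycle type of $\sigma$. The graph is cubic when $\tau$ is an involution.

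**Theorem 2.** *There is an absolute constant $n_0$ such that for all $n\ge n_0$ and all prime powers $q$, the Cayley graph of $GL(n,q)$ with the two generators from Section 1.2 has a Hamilton cycle.*

**Theorem 3.** *Fix a finite set $\Sigma$ and a non-identity bijection of $\Sigma^r$. Let $\tau$ apply this bijection to the first $r$ coordinates of $\Sigma^n$, and let $\sigma$ rotate the coordinates. For all large $n$, the graph $\mathrm{Cay}(\langle\sigma,\tau\rangle,\{\sigma,\tau\})$ has a Hamilton cycle.*

All three follow from Theorem 4 below. The thresholds are large, and we obtain Hamilton cycles but not the Hamilton connectivity studied in [10]. Conjecture 1 itself remains open.

### 1.4. Related work

The closest earlier results concern particular generating pairs. Compton and Williamson [6] solved the undirected sigma-tau problem, Sawada and Williams [22] solved the directed one, and Stong [23] treated wreath products of cyclic groups. Ruskey and Savage [21] handled certain sets of involutions containing a transposition. Pak and Radoičić [18] collect criteria that apply when the generators satisfy special short relations.

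Among general results, Conjecture 1 is known for degree at least $|G|^{1-c}$ [4], for several classes of expanders of large degree [5, 9], and for graphs of prime-power order [25, 14]. Ma and Zhao [13] recently found cycles of linear length in all connected vertex-transitive graphs. For the diameter of $S_n$, the hypothesis that one generator has small support was studied by Babai, Beals and Seress [3].

We merge the cycles formed by $\sigma$ along a tree-like hypergraph, an idea used by Mütze, Nummenpalo and Walczak [16]. Our zigzags resemble the doubly adjacent sequences of [6]. We find the hypergraph by the absorbing method of Rödl, Ruciński and Szemerédi [20], with whole $\sigma$-cycles as the absorbed objects.

## 2. Preliminaries

The graph $\mathrm{Cay}(G,S)$ has vertex set $G$ and edges $\{g,gx\}$ for $x\in S$. Inversion is an isomorphism to the graph defined by left multiplication. All actions are on the right.

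Let $G=\langle\sigma,\tau\rangle$ be a finite group acting on a set. Fix a cycle $\Lambda$ of $\sigma$ in this action. Let $n=|\Lambda|$ and let $s$ be the order of $\sigma$, so $n$ divides $s$. For $j\in\mathbb Z_s$ write
$$w^{(j)}=\sigma^jw\sigma^{-j},\qquad t_j=\tau^{(j)}.$$
The *length* of $w$ is the least number of factors $t_j^{\pm1}$ with product $w$. Its *support* $\operatorname{supp}(w)$ is the set of points **of $\Lambda$** that it moves. The support of a set is the union of the supports of its elements. We use two elementary facts.

- **(S1)** We have $\operatorname{supp}(vw)\subseteq\operatorname{supp}(v)\cup\operatorname{supp}(w)$ and $\operatorname{supp}(w^{(j)})=\operatorname{supp}(w)\sigma^{-j}$.
- **(S2)** A point moved by $w$ and fixed by $v$ and $v'$ is moved by $vwv'$.

The *ring* of $g$ is the coset $g\langle\sigma\rangle$, viewed as a cycle in the Cayley graph. Relative to $g$, its edge $\{g\sigma^i,g\sigma^{i+1}\}$ has *position* $i$. A set $U\subseteq G$ is *separated* if $\operatorname{supp}(g^{-1}h)\ne\emptyset$ for all distinct $g,h\in U$.

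A *cluster* is a separated set whose elements lie in distinct rings, together with a cycle whose vertex set is the union of these rings. The edges of these rings that the cycle omits are its *cuts*. An element is a *port* if its ring contains exactly one cut. A cluster has *complexity* at most $k$ if it has at most $k$ elements, each of length at most $k$, and at most $k$ cuts.

If $U$ is a cluster, then so is $gU$, with the same cut positions. So is $U^{(j)}$, which has the same rings as $\sigma^jU$ and whose cut positions are increased by $j$.

A *zigzag* is a nonempty word $t_{i_1}^{\pm1}\cdots t_{i_m}^{\pm1}$ with value $1$ such that

- cyclically consecutive integers $i_a$ differ by exactly $1$, and
- every nonempty proper factor (block of consecutive letters) has nonempty support.

**Definition 1.** The pair $(\sigma,\tau)$ is *$k$-local on $\Lambda$* if the following hold.

- **(L1)** $s\le n^k$ and $|\operatorname{supp}(\tau)|\le k$.
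- **(L2)** There is a zigzag with at most $k$ letters.
- **(L3)** There is a cluster $P$ of complexity at most $k$ with ports $1$ and $u\ne1$ such that $u^{(j)}$ commutes with $\tau$ for all but at most $ks/n$ values $j\in\mathbb Z_s$.

**Theorem 4.** *For every $k$ there is $n_0$ such that $\mathrm{Cay}(G,\{\sigma,\tau\})$ has a Hamilton cycle whenever $(\sigma,\tau)$ is $k$-local on a cycle of length $n\ge n_0$.*

From now on, $n$ is large in terms of $k$, and implied constants depend only on $k$. Elements, sets and clusters are *bounded* if their lengths, sizes and numbers of cuts are $O(1)$. *Almost all $j$* means all but $O(s/n)$ elements of $\mathbb Z_s$. A power of $\sigma$ has support $\emptyset$ or $\Lambda$, so the elements of a bounded separated set automatically lie in distinct rings.

We need two matching results. The first is the nibble theorem with reserves of Delcourt and Postle [7], in the form stated in [8, Section 2].

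**Theorem 5.** *For $r\ge2$ and $\beta\in(0,1)$ there is $\gamma>0$ such that the following holds for all large $D$. Let $H$ be an $r$-uniform multihypergraph with codegrees at most $D^{1-\beta}$ that is the edge-disjoint union of $H_1$ and $H_2$. Put $\mathcal A=V(H_1)\cap V(H_2)$, and suppose that every edge of $H_2$ has exactly one vertex in $\mathcal A$. Suppose further that*

- *in $H_1$, all degrees are at most $D$, and those in $\mathcal A$ are at least $(1-D^{-\beta})D$;*
- *in $H_2$, the degrees outside $\mathcal A$ are at most $D$, and those in $\mathcal A$ are at least $D^{1-\gamma}$.*

*Then $H$ has a matching that covers $\mathcal A$.*

**Theorem 6** (Aharoni and Berger [1])**.** *Let a matroid and a graph of maximum degree at most $\Delta$ have the same ground set. If the matroid has $2\Delta$ disjoint bases, then some base is an independent set of the graph.*

We also use the theorem of Nash-Williams and Tutte that a $2t$-edge-connected multigraph has $t$ edge-disjoint spanning trees [17]. For the bounded differences inequality and the local lemma, see [2].

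## 3. Lemmas for joining rings

The first three lemmas do not use (L3).

**Lemma 7.** *There is a cluster $W$ of complexity at most $k$ that contains $1$ and $\tau$, has even size at least $4$, and has all its elements as ports.*

*Proof.* Let $p_a$ be the product of the first $a$ letters of the zigzag, with $a$ taken modulo $m$. These elements are distinct and separated. The $a$-th letter gives a $\tau$-edge between $p_{a-1}\sigma^{i_a}$ and $p_a\sigma^{i_a}$. Thus we can enter the ring of $p_a$ at $p_a\sigma^{i_a}$, walk the long way round, and leave at its neighbor $p_a\sigma^{i_{a+1}}$. This gives a cycle with one cut in each ring. After a shift and a left translation, the first letter joins $1$ and $\tau$.

The indices form a closed walk on $\mathbb Z$, so $m$ is even. If $m=2$, then $\operatorname{supp}(\tau)$ is nonempty and $\sigma$-invariant, contrary to $n>k$. ∎

**Lemma 8.**

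*(a) If $U$ and $V$ are separated and have disjoint supports, then the products $gv$ with $g\in U$ and $v\in V$ are distinct and form a separated set.*

*(b) If $w$ is bounded and has nonempty support, then each ring contains $w^{(j)}$ for only $O(s/n)$ values of $j$.*

*Proof.* (a) Consider $v^{-1}(g^{-1}g')v'$. If $g\ne g'$, it has nonempty support by (S2). If $g=g'$, use that $V$ is separated.

(b) If $w^{(j')}=w^{(j)}\sigma^r$, then $\sigma^r$ has bounded support, so it fixes $\Lambda$ pointwise. Hence $w^{(j)}$ and $w^{(j')}$ have equal supports. By (S1), this leaves $O(1)$ choices for $j'-j$ modulo $n$. ∎

**Lemma 9 (Gluing lemma).** *Let $C$ and $C'$ be cycles whose common vertices form a ring $R$. Suppose that $C'$ contains every edge of $R$ except $e$, and that $C$ contains $e$. Then there is a cycle on $V(C)\cup V(C')$ that retains all edges of $C$ except $e$ and all edges of $C'$ outside $R$.*

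*Proof.* Replace $e$ in $C$ by the path of $C'$ that runs outside $R$. ∎

Let $U$ and $V$ be bounded clusters, let $g\in U$, and let $1$ be a port of $V$. For $j$ outside $O(1)$ residue classes modulo $n$, the supports of $U$ and $V^{(j)}$ are disjoint, and the cut of $gV^{(j)}$ in the ring of $g$ is not a cut of $U$. Then $U\cup gV^{(j)}$ is a cluster by Lemmas 8 and 9. We call this *attaching $V$ at $g$*. The other ports of $V$ remain ports.

**Lemma 10.** *Let $g\ne h$ be elements of a bounded cluster $L$. For almost all $j$, the set*
$$K=gP^{(j)}\cup Lu^{(j)}\cup hP^{(j)}$$
*is a cluster with $K\cap L=\{g,h\}$. Both $g$ and $h$ are ports of $K$, with cuts at position $j+i_0$, where $i_0$ depends only on $P$.*

*Proof.* By (L3), for almost all $j$ the element $u^{(j)}$ commutes with each of the boundedly many $t_i$ needed to write the elements of $L$. So $Lu^{(j)}=u^{(j)}L$ is a cluster whose cut positions do not depend on $j$. By Lemma 8(a) applied to $LP^{(j)}$, the set $K$ is separated, its three parts overlap only in $gu^{(j)}$ and $hu^{(j)}$, and $K\cap L=\{g,h\}$. For almost all $j$ the cuts in the two shared rings are distinct, so Lemma 9 applies twice. ∎

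We call $K$ a *bridge* between $g$ and $h$. When we choose several bridges for $L$, we make the supports of $L,P^{(j_1)},P^{(j_2)},\dots$ pairwise disjoint. By Lemma 8(a), the bridges are then disjoint outside $L$, and their union with $L$ is separated.

The next lemma provides a cluster from which a single ring can be removed.

**Lemma 11 (Absorbing lemma).** *There are bounded clusters $A$ and $A\cup\{v\}$, with $v\notin A$, that both have $1$ as a port with the same cut.*

*Proof.* The number $d=\gcd(|W|-1,|P|-1)$ is odd. We first construct a cluster $U$ with $|U|-1$ coprime to $d$.

Choose $g,h\in W$ that are not consecutive along the zigzag, and let $e_g,e_h$ be the cuts of $W$ in their rings. Outside these two rings, the cycle of $W$ consists of two paths $Q_1,Q_2$. Each joins an end of $e_g$ to an end of $e_h$ and covers at least one whole ring. Take a bridge $K$ between $g$ and $h$ whose cycle contains $e_g$ and $e_h$. Delete these two edges from it, and add $Q_1$ and $Q_2$.

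We have $|K|=2|P|+|W|-2\equiv1\pmod d$, so the resulting subgraph covers $|W|+|K|-2\equiv0\pmod d$ rings. If it is a single cycle, we obtain $U$ with $|U|-1\equiv-1$. Otherwise it consists of two cycles, one containing $Q_1$ and the other $Q_2$. Take a second bridge for $W$, between a ring covered by $Q_1$ and one covered by $Q_2$, and glue it to both cycles. This gives $U$ with $|U|-1\equiv-2$. In both cases $|U|-1$ is coprime to $d$.

Attaching $W$ preserves this residue and supplies a port. After a translation we may therefore assume that $1$ is a port of $U$. The numbers $|W|-1$, $|P|-1$ and $|U|-1$ have greatest common divisor $1$, so two of their positive integer combinations differ by $1$. By attaching the corresponding copies at $1$, we obtain bounded clusters $U_1,U_2$ with
$$U_1\cap U_2=\{1\},\qquad |U_2|=|U_1|+1,$$
such that $L=U_1\cup U_2$ is also a cluster.

Choose $v\in U_2\setminus\{1\}$. Match $U_1\setminus\{1\}$ with $U_2\setminus\{1,v\}$, and join the matched pairs by disjoint bridges for $L$ whose cuts avoid those of $U_1$ and $U_2$. Each bridge meets $U_1$ in one port and $U_2$ in the other. Gluing all the bridges to $U_1$ gives a cluster $A$. Gluing them to $U_2$ instead gives the cluster $A\cup\{v\}$. Finally, attach the same copy of $W$ to both at $1$, and translate one of its new ports to $1$. ∎

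## 4. Proof of Theorem 4

We first partition all rings into large clusters containing removable rings. We then use some of the removable rings to connect these clusters in a tree.

### 4.1. Tiles, links and detours

Let $a=|A|\ge2$. Attach $M$ shifted copies of $A\cup\{v\}$ to one another at $1$. The resulting *tile* $T_M$ has $1+Ma$ elements. We call its $M$ copies of $v$ *flexible*, since deleting any subset of them leaves a cluster. By the cuts of a tile we mean all cuts of all these clusters.

Put $w_W=\tau$ and $w_P=u$. For $g\in G$ and $L\in\{W,P\}$, the translate $gL$ is a *link*. Its *ends* are the rings of $g$ and $gw_L$, and its other rings are *inner*. We count links as pairs $(g,L)$ and identify $gP^{(j)}$ with the link $g\sigma^jP$. Each ring belongs to at most $2ks$ links.

A *chain* is a sequence of links
$$gP^{(i)},\quad gL,\quad gw_LP^{(i')},$$
where $P^{(i)}$, $L$ and $P^{(i')}$ have pairwise disjoint supports. Either or both outer links may be omitted. Write $gU$ for the union of the links and $gx,gy$ for the two free ends. The set $U$ is separated by Lemma 8(a).

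For almost all $j$, the supports of $U$ and $P^{(j)}$ are disjoint and $u^{(j)}$ commutes with every element of $U$. For such $j$, the *$j$-th detour* of the chain consists of

- the link $gxP^{(j)}$,
- the links of the chain with $g$ replaced by $gu^{(j)}$, and
- the link $gyP^{(j)}$.

It also leads from the ring of $gx$ to the ring of $gy$. By Lemma 8(a), its links have no rings in common, except that consecutive links share an end.

Choose the constants
$$c=2^{-11}(3a)^{-5k},\qquad M>64k^2/c.$$
Let $T=T_M$ and $N=|T|$, and put $p=N^{1-N}2^{-\kappa}$, where $\kappa$ is the number of cuts of $T$. Choose a second tile $T'$ whose size $N'\ge N$ satisfies $N'N^{2-N'}<p/2$. Fix flexible elements $f\in T$ and $f'\in T'$.

### 4.2. A random labeling

Give every ring a label from $T$, and color every ring edge red or blue. A ring is *spare* if its label is a flexible element other than $f$, and *terminal* otherwise.

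A link is *usable* if its ends are terminal, its inner rings are spare, and its cuts in the two ends are blue. A detour is *good* if its links satisfy these conditions, except possibly for the labels of the two ends of the chain.

A translate $gT$ is a *main tile* if its cuts are red and the ring of $gt$ has label $t$ for every $t\in T$. A translate $gT'$ is a *reserve tile* if its cuts are red and the ring of $gt$ has label $f$ for every $t\neq f'$. The ring of $gf'$ is its *root*. We count tiles by their translating elements $g$.

**Lemma 12.** *The labels and colors can be chosen so that:*

1. *every ring belongs to $(p\pm n^{-1/3})s$ main tiles;*
2. *every ring is the root of $\Omega(s)$ reserve tiles, and a non-root ring of at most $ps$ reserve tiles;*
3. *for every $g$, the ring of $gu^{(j)}$ is terminal for at least $s/4$ values of $j$;*
4. *every chain has a good detour for at least $cs$ values of $j$.*

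*Proof.* Choose all labels and colors independently and uniformly. For (1) and (2), fix $h\in G$ and an element $t$ of the tile. Consider the $s$ translates by $h\sigma^jt^{-1}$, which place $t$ in the ring of $h$. Count those that satisfy all the requirements except the one on the label of this ring. For (3) and (4), take the counts in the statement.

Each count is a sum of at most $s$ indicators indexed by $j$, and each indicator depends on $O(1)$ rings and edges. Every such ring has the form $gw^{(j)}\langle\sigma\rangle$, where $g,w$ are independent of $j$ and $w$ is bounded with nonempty support. Every such edge either lies in one of these rings, or lies in a fixed ring at position $j$ plus a constant.

By Lemma 8(b), each random choice therefore affects $O(s/n)$ indicators. These effects sum to $O(s)$, so their squares sum to $O(s^2/n)$. By the bounded differences inequality, a count deviates from its mean by more than $sn^{-1/3}$ with probability $\exp(-\Omega(n^{1/3}))$.

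Up to left translation there are $O(s^2)$ counts, each involving $O(s)$ random choices. The stabilizer of a ring or an edge has order $O(s)$. Hence each count shares a random choice with only $s^{O(1)}=n^{O(1)}$ others. By the local lemma, all counts can simultaneously be within $sn^{-1/3}$ of their means.

The means for (1) equal $ps$. For (2), they are $\Omega(s)$ when $t=f'$, and at most $N^{2-N'}s$ for each other $t$. A ring is terminal with probability at least $1/2$, which gives (3), and spare with probability $(M-1)/N\ge1/(3a)$. A detour imposes conditions on at most $5k$ distinct rings and requires at most ten edges to be blue. So it is good with probability at least $2c$, which gives (4). ∎

Fix such a choice.

### 4.3. Partitioning the rings

**Lemma 13.** *The rings can be partitioned into parts, each containing at least $M$ terminal rings, such that deleting any set of spare rings from a part leaves a cluster with only red cuts.*

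*Proof.* Let $\mathcal A$ be the set of all rings, and introduce a formal copy of every ring labeled $f$. The edges of $H_1$ are the main tiles, padded to size $N'$ with private new vertices. Each reserve tile gives an edge of $H_2$, consisting of its root and the *copies* of its other rings.

Put $D=(p+n^{-1/3})s$ and $\beta=1/(4k)$, so that $D^\beta=O(n^{1/4})$. By Lemma 8(b), the codegrees are $O(s/n)\le D^{1-\beta}$. Lemma 12 gives the degree conditions of Theorem 5. We obtain a matching that covers $\mathcal A$.

Every ring now belongs to exactly one selected main tile, or is the root of exactly one selected reserve tile, but not both. Call this tile its *home*. A ring labeled $f$ may occur in one further tile through its copy. In that case, delete the ring from its home, where it occupies the flexible place $f$ or $f'$. This produces a partition.

A spare ring is also flexible in its home, so it can be deleted as well. Finally, a main tile retains at least $N-M\ge M$ terminal rings, and a reserve tile retains at least $N'-1\ge M$. ∎

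### 4.4. Connecting the parts

Let $\Gamma$ be the multigraph whose vertices are the parts from Lemma 13. Each usable link gives an edge between the parts containing its ends.

**Lemma 14.** *Every edge cut of $\Gamma$ has at least $8k^2s$ edges.*

*Proof.* Suppose that some cut is smaller. It divides the terminal rings into two sides, and fewer than $8k^2s$ usable links cross between them. Call a ring *heavy* if it is an end of at least $cs/4$ crossing links, and *light* otherwise. There are at most $64k^2/c<M$ heavy rings. Hence there are light terminal rings $Z$ and $Z'$ on opposite sides.

We first find a crossing link with light ends. Since $G=\langle\sigma,\tau\rangle$, there are rings $Z=R_0,R_1,\dots,R_\ell=Z'$ such that consecutive ones are the ends of a translate of $W$. Put $Z_0=Z$ and $Z_\ell=Z'$.

For $0<i<\ell$ in turn, choose a link $gP^{(j)}$ with $g\in R_i$ whose other end $Z_i$ is light and terminal. We also require the disjointness of supports that makes these links and the translates of $W$ into chains from $Z_{i-1}$ to $Z_i$. By Lemma 12(3) there are at least $s/4$ choices of $j$ with a terminal end. The other requirements exclude only $O(s/n)$ of them.

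By Lemmas 12(4) and 8(b), each of these chains has a good detour avoiding all heavy rings. Together, these detours form a walk of usable links from $Z$ to $Z'$. One of its links crosses the cut, and its ends are light.

Now let $gL$ be any crossing link with light ends. It has at least $cs$ good detours
$$gP^{(j)},\quad gu^{(j)}L,\quad gw_LP^{(j)}.$$
By lightness, the first link crosses for fewer than $cs/4$ values of $j$, and the same holds for the last. For all the other good detours, the middle link crosses. After discarding $O(s/n)$ values, at least $cs/4$ remain for which the middle link also has light ends and $\operatorname{supp}(u^{(j)})$ avoids a prescribed bounded set.

Iterate this $k+1$ times. We obtain at least $(cs/4)^{k+1}$ sequences $(j_1,\dots,j_{k+1})$ for which
$$g\,u^{(j_1)}\cdots u^{(j_{k+1})}L$$
is a crossing link and the factors $u^{(j_i)}$ have disjoint supports. By (S2), the support of their product contains the support of each factor. A given product therefore arises from only $O((s/n)^{k+1})$ sequences. Thus there are $\Omega(n^{k+1})$ crossing links, which is a contradiction because $s\le n^k$. ∎

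*Proof of Theorem 4.* If there is only one part, we are done. Otherwise, say that two usable links *conflict* if they share a ring. Each link conflicts with at most $\Delta=2k^2s$ others. By Lemma 14, the multigraph $\Gamma$ has $2\Delta$ edge-disjoint spanning trees. Theorem 6, applied to its graphic matroid, gives a spanning tree whose links have no rings in common.

Delete the inner rings of these links from their parts. They are spare, so every part remains a cluster with red cuts. Each tree link meets exactly two of these clusters, in one port each, and its cuts there are blue. We can therefore apply Lemma 9 at both ends of every tree link in turn. The result is one cycle covering all rings. ∎

## 5. Matrices and shift registers

In this section $\tau$ commutes with all but boundedly many of the $t_j$, and $s=n$. So (L3) follows from (L2) by taking $P=W$ and $u=\tau$.

*Proof of Theorem 2.* Let $GL(n,q)$ act on row vectors, and let $\Lambda=\{e_i:i\in\mathbb Z_n\}$ be the standard basis. Only the identity has empty support. Replacing $\sigma$ by its inverse if necessary, $t_i$ maps
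$$e_i\mapsto e_i+e_{i+1},\qquad e_{i+2}\mapsto\alpha e_{i+2},$$
and fixes the other basis vectors. Hence $|\operatorname{supp}(\tau)|\le2$, and $t_j$ commutes with $\tau$ unless $j\in\{\pm1,\pm2\}$.

Put $x=t_0$, $y=t_1$ and $z=xyx^{-1}$. The matrix $z$ adds $\alpha^{-1}e_2$ to both $e_0$ and $e_1$, fixes $e_2$, and multiplies $e_3$ by $\alpha$. It therefore commutes with $y$, which gives
$$y\,x\,y\,x^{-1}y^{-1}x\,y^{-1}x^{-1}=1.$$
The prefixes of this word are $1,y,z,yz$ and their right multiples by $x$. The first four are distinct, since $y\ne1$ fixes $e_0$ and $z$ does not. The coefficient of $e_1$ in the image of $e_0$ distinguishes them from the other four. So the word is a zigzag over every field, and $(\sigma,\tau)$ is $8$-local for every $q$. ∎

*Proof of Theorem 3.* Let the group act on the functions $\Sigma^n\to\Sigma$, and let $\Lambda$ be the set of coordinate projections. Again only the identity has empty support. Also $|\operatorname{supp}(\tau)|\le r$, and $t_j$ commutes with $\tau$ for all but at most $2r$ values of $j$.

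The element $w=t_0t_1^{-1}$ acts on $r+1$ coordinates, so its order $m$ is bounded. The prefixes $w^i$ and $w^it_0$ of the word $(t_0t_1^{-1})^m$ are distinct unless $t_0\in\langle w\rangle$. In that case $t_0$ and $t_1$ would be elements of equal order in a cyclic group. They would generate the same subgroup and so have equal supports, contrary to (S1). Thus the word is a zigzag, and Theorem 4 applies. ∎

## 6. Permutations

We now prove Theorem 1. Here $\sigma$ may have short cycles, so a nontrivial element can have empty support on $\Lambda$. Moreover, $\tau$ need not commute with any of its other shifts.

Let $\Omega$ be the set of points, and let $E$ be the set of points moved by $\tau$. By transitivity, every cycle of $\sigma$ meets $E$. Thus $\sigma$ has at most $k$ cycles, and $E$ divides them into at most $k$ arcs. Let $\Lambda$ be the cycle containing a longest arc. There are $a,b\in E\cap\Lambda$ with
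$$a\sigma^{-i}\notin E\quad\text{and}\quad b\sigma^{i}\notin E\qquad\text{for }0<i<|\Omega|/k. \tag{1}$$
We have $n\ge|\Omega|/k$ and $s\le|\Omega|^k\le n^{2k}$, so (L1) holds with parameter $2k$.

By (1), the point $a\sigma^{-q}$ is moved by $t_q$ and fixed by $t_i$ for $0<q-i<|\Omega|/k$. The point $b\sigma^{-q}$ has the symmetric property. Together with (S2), this gives the following fact.

- **(F)** A word with indices in a bounded interval has nonempty support if its largest or its smallest index occurs exactly once.

**Lemma 15.** *There is a zigzag of bounded length.*

*Proof.* Put $\rho=\tau\sigma$ and $\gamma_j=t_0t_1\cdots t_{j-1}=\rho^j\sigma^{-j}$. Then $\gamma_jt_j\gamma_j^{-1}=\rho^j\tau\rho^{-j}$. Let
$$C=3k+1,\qquad z=a\rho\tau^{-1},\qquad z'=a\sigma^2\rho^{-2},\qquad E^+=E\cup\{z,z'\}.$$

**Step 1: choosing a scale.** There is a bounded $d\ge2$ such that every $x\in E^+$ satisfies
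$$x\rho^d=x,\qquad\text{or}\qquad x\rho^{cd}\notin E^+\ \text{ for all }0<|c|\le C. \tag{2}$$
Indeed, let $d_0=2$ and $d_{i+1}=(Cd_i)!$. A violation of (2) is witnessed by a triple $(x,x',c)$ with $x\rho^{cd}=x'$. If the same triple is a witness for $d_i$ and $d_j$ with $i<j$, then the $\rho$-cycle of $x$ has length at most $Cd_j$. This length divides all later terms. So each of the boundedly many triples is a witness at most twice, and some term of bounded index satisfies (2).

**Step 2: finding commuting conjugates.** Let $E_0$ be the set of points of $E$ fixed by $\rho^d$, and let $E_1=E\setminus E_0$. For $0\le c\le C$ put $\theta_c=\rho^{cd}\tau\rho^{-cd}$. This permutation is obtained from $\tau$ by renaming each $x\in E_1$ as $x_c=x\rho^{-cd}$. By (2), all the points $x_c$ are distinct and lie outside $E_0$. Define
$$\pi=\pi_0\pi_1\cdots\pi_{k-1},\qquad \pi_i=\theta_{3i+2}^{-1}\,\theta_{3i+1}\,\theta_{3i+3}^{-2}.$$

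Consider $y\in E_0$. If $y\tau^{-1}\in E_1$, then $\pi_i$ sends $y$ to $(y\tau^{-1})_{3i+2}$. Otherwise the first two factors return $y$ to itself, and the third sends it to $y\tau^{-2}\in E_0$ or to $(y\tau^{-2})_{3i+3}$. A renamed point reached in this way is fixed by all later factors of $\pi$. So if the $\tau$-cycle of $y$ meets $E_1$, then $y\pi=x_c$ for some $x\in E_1$ and $c<C$.

Furthermore, $\pi$ fixes $E_1$ pointwise and acts as a power of $\tau$ on every $\tau$-cycle contained in $E_0$. Hence $\pi^{-1}\tau\pi$ and $\theta_C$ agree on those cycles, and elsewhere they move disjoint sets. In particular, they commute.

**Step 3: forming the word.** Let $h=Cd$, and start with $t_1t_2\cdots t_{h-1}$. For each $0\le i<k$, put $r=(3i+1)d$ and $q=r+d$. Replace the letter $t_{q+d}$ by its inverse, and replace $t_q$ by
$$V_i=t_q^{-1}t_{q-1}^{-1}\cdots t_{r+1}^{-1}\,t_r\,t_{r+1}\cdots t_q=\gamma_{q+1}^{-1}\theta_{3i+1}\gamma_{q+1}.$$
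Call the resulting word $B$. Since
$$\gamma_qV_i=\theta_{3i+2}^{-1}\theta_{3i+1}\gamma_{q+1},\qquad \gamma_{q+d}\,t_{q+d}^{-1}=\theta_{3i+3}^{-2}\gamma_{q+d+1},$$
we have $t_0B=\pi\gamma_h$. By Step 2, $t_0$ commutes with $Bt_hB^{-1}=\tau^{-1}\pi\theta_C\pi^{-1}\tau$. Therefore
$$t_0\,B\,t_h\,B^{-1}\,t_0^{-1}\,B\,t_h^{-1}\,B^{-1}=1. \tag{3}$$
Cyclically consecutive indices in this word differ by $1$.

**Step 4: checking its factors.** A nonempty proper factor of (3) has the same support as its cyclic complement. One of the two contains at most two of the four letters with index $0$ or $h$. If it contains one or two, then (F) applies. It therefore suffices to consider a nonempty factor $Y$ of $B$.

By (F), we may assume that the largest index $m$ of $Y$ is repeated. Then $Y$ ends with the part $t_m^{-1}\cdots t_r\cdots t_m$ of some $V_i$. If $Y$ equals this part, its smallest index occurs once. Otherwise $m=q$ and $Y=Y't_{q-1}V_i$, where all indices in $Y'$ are at most $q-2$.

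We show that this $Y$ moves $\lambda=a\sigma^{1-q}$. The word $Y'$ fixes $\lambda$, and $t_{q-1}$ sends it to $\mu=a\tau\sigma^{1-q}\ne\lambda$. If $V_i$ fixes $\mu$, we are done.

Otherwise $\theta_{3i+1}$ moves $\mu\gamma_{q+1}^{-1}=z\rho^{-q}$, which means that $z\rho^{-d}\in E$. By (2), $z\rho^d=z$, and hence
$$\lambda Y=z\tau\rho^{-r}\gamma_{q+1}=a\rho^{d+2}\sigma^{-q-1}.$$
This equals $\lambda$ only if $a\rho^d=z'$. That is excluded by (2), since (1) gives $a\rho^{-d}=a\sigma^{-d}\ne a$. ∎

**Lemma 16.** *Condition (L3) holds with a parameter depending only on $k$.*

*Proof.* Let $K$ be large in terms of $k$. Since $\sigma$ has at most $k$ cycles, there is $\eta\in\{n,n/K,\dots,n/K^k\}$ such that no cycle length lies in $[\eta/K,\eta)$. Call a cycle *long* if its length is at least $\eta$, and *short* otherwise. In particular, $\Lambda$ is long.

It suffices to find a bounded cluster with ports $1$ and $u$, where $u$ is a conjugate of $\tau$ that moves only points on long cycles. Indeed, $u^{(j)}$ and $\tau$ then move disjoint sets for all but at most $k^2s/\eta=O(s/n)$ values of $j$.

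Start with $P=W$ and $u=\tau$. Given $P$ and $u$, we can attach $\tau^{-1}W$ at both $1$ and $u$ with the same shift $j$, and multiply the result on the left by $t_j$. The new cluster has ports $1$ and $t_jut_j^{-1}$. This step is possible for all $j$ outside boundedly many residue classes modulo $n$. It replaces the points moved by $u$ with their images under $t_j^{-1}$.

Form a digraph on the cycles of $\sigma$, with an arc from the cycle of $x$ to that of $x\tau^{-1}$ for each $x\in E$. It is strongly connected, by transitivity. Suppose that $u$ moves a point $y$ on a short cycle of length $\ell$. Choose $x\in E$ on that cycle whose arc begins a shortest path to a long cycle. If $y\sigma^j=x$, then $yt_j^{-1}$ lies on the next cycle of this path.

The equation $y\sigma^j=x$ holds for $j=j_0,j_0+\ell,\dots,j_0+(K-1)\ell$ with a suitable $j_0$. These $K$ values are distinct modulo the length of every long cycle. At most $k^2$ of them make $t_j$ move a point that is moved by $u$ and already lies on a long cycle. Boundedly many more are excluded by the attaching conditions. Choose one of the remaining values.

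We treat the points moved by $u$ one at a time, so at most $k^2$ steps are needed. The complexity of $P$ and the number of excluded values are therefore bounded in terms of $k$, independently of $K$. Hence a sufficiently large $K$ works at every step. ∎

*Proof of Theorem 1.* By Lemmas 15 and 16, the pair $(\sigma,\tau)$ is $k'$-local on $\Lambda$ for some $k'$ depending only on $k$. Since $|\Lambda|\ge|\Omega|/k$, Theorem 4 applies. ∎

## 7. Open questions

1. **More generators.** Does Theorem 1 hold for every generating set that contains a permutation of bounded support? Our method needs long rings, and with three or more generators all of them may have small order.
2. **Prescribed ends.** Are these graphs Hamilton connected or Hamilton laceable, as the strong Lovász conjecture of [10] predicts?
3. **Arbitrary matrices.** Does Theorem 1 have an analogue for generating pairs of $SL(n,q)$ that contain a transvection?
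4. **Algorithms.** Can the listing in Theorem 2 be generated with polynomial delay, in the tradition of [11]? Does it exist for every $n\ge3$?

## References

1. R. Aharoni, E. Berger. The intersection of a matroid and a simplicial complex. *Trans. Amer. Math. Soc.* 358 (2006).
2. N. Alon, J. Spencer. *The Probabilistic Method*, 4th ed. Wiley, 2016.
3. L. Babai, R. Beals, Á. Seress. On the diameter of the symmetric group: polynomial bounds. *SODA* 2004.
4. B. Bedert, N. Draganić, A. Müyesser, M. Pavez-Signé. The Lovász conjecture holds for moderately dense Cayley graphs. arXiv:2603.08675.
5. D. Bradač, O. Janzer. Hamiltonicity of regular sublinear expanders. arXiv:2605.15043.
6. R. C. Compton, S. G. Williamson. Doubly adjacent Gray codes for the symmetric group. *Linear Multilinear Algebra* 35 (1993).
7. M. Delcourt, L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.
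8. M. Delcourt, L. Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855.
9. N. Draganić, R. Montgomery, D. Munhá Correia, A. Pokrovskiy, B. Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603.
10. P. Gregor, H. P. Hoang, A. Merino, O. Mička. Generating all invertible matrices by row operations. arXiv:2405.01863.
11. D. E. Knuth. *The Art of Computer Programming*, Vol. 4A. Addison-Wesley, 2011.
12. L. Lovász. Problem 11. In *Combinatorial Structures and Their Applications*. Gordon and Breach, 1970.
13. J. Ma, Z. Zhao. Linear circumference in vertex-transitive graphs. arXiv:2610.02053.
14. F. Maghsoudi, D. Marušič, B. Miraftab. Hamilton cycles in vertex-transitive graphs of prime-power order. arXiv:2611.13415.
15. T. Mütze. Combinatorial Gray codes—an updated survey. arXiv:2202.01280.
16. T. Mütze, J. Nummenpalo, B. Walczak. Sparse Kneser graphs are Hamiltonian. *J. London Math. Soc.* 103 (2021).
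17. C. St. J. A. Nash-Williams. Edge-disjoint spanning trees of finite graphs. *J. London Math. Soc.* 36 (1961).
18. I. Pak, R. Radoičić. Hamiltonian paths in Cayley graphs. *Discrete Math.* 309 (2009).
19. E. Rapaport-Strasser. Cayley color groups and Hamilton lines. *Scripta Math.* 24 (1959).
20. V. Rödl, A. Ruciński, E. Szemerédi. A Dirac-type theorem for 3-uniform hypergraphs. *Combin. Probab. Comput.* 15 (2006).
21. F. Ruskey, C. Savage. Hamilton cycles that extend transposition matchings in Cayley graphs of $S_n$. *SIAM J. Discrete Math.* 6 (1993).
22. J. Sawada, A. Williams. Solving the sigma-tau problem. *ACM Trans. Algorithms* 16 (2020).
23. R. Stong. On Hamiltonian cycles in Cayley graphs of wreath products. *Discrete Math.* 65 (1987).
24. W. C. Waterhouse. Two generators for the general linear groups over finite fields. *Linear Multilinear Algebra* 24 (1989).
25. D. Witte. Cayley digraphs of prime-power order are Hamiltonian. *J. Combin. Theory Ser. B* 40 (1986).
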